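\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\fo}{\operatorname{fo}}
\title{Directional Affine Dispersers Require\\De Morgan Circuits of Size $5.001n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A directional affine disperser is a Boolean function whose derivative in
every nonzero direction is nonconstant on every affine subspace of large
dimension. We prove that every such function on $n$ bits, for dimension
$o(n)$, requires at least $5.001n$ gates in a De Morgan circuit with free
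negations. The previous bound for these functions was $5n-o(n)$
(Iwama--Morizumi, MFCS '02). It had been the limit of gate elimination in
this basis, and the mixedness property behind it cannot give more
(Amano--Tarui, TAMC '08). Our proof postpones some substitutions until the
disperser property guarantees that they remove an additional gate.

The theorem applies to the explicit functions of Li--Zhong (CCC '24).
As a bound for \emph{some} function in $\mathsf P$, it falls short of a
recently reported superlinear bound for element distinctness. That bound
concerns a different function and does not imply the theorem.
\end{abstract}

\section{Introduction}

A De Morgan circuit consists of binary AND and OR gates and negations, and
its size is the number of binary gates. Equivalently, it is a circuit over
the basis $U_2$ of all binary gates other than parity and its complement.
Lower bounds in this model have traditionally been proved by gate
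elimination: one finds a substitution that removes several gates while
preserving some property of the function, and then repeats.

Schnorr~\cite{Sch74} proved a lower bound of $3n-3$ in this way, and
Zwick~\cite{Zwi91} proved $4n-O(1)$. Lachish and Raz~\cite{LR01} obtained
$4.5n-o(n)$, which Iwama and Morizumi~\cite{IM02} raised to $5n-o(n)$.
The last bound holds for every $(n-o(n))$-mixed function, meaning that
distinct assignments to any $n-o(n)$ variables give distinct subfunctions.
Amano and Tarui~\cite{AT08} then constructed such a function with circuits
of size $5n+o(n)$. This left the question of whether a stronger
pseudorandom property can take gate elimination past $5n$.
We show that it can.

\subsection{Our Results}

We use the following strengthening of mixedness, introduced by Gryaznov,
Pudl\'ak, and Talebanfard.

\begin{definition}[Directional affine disperser~\cite{GPT22}]
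A function $f:\F_2^n\to\F_2$ is a directional affine disperser for
dimension $k$ if, for every nonzero $a\in\F_2^n$, the function
$f(x)+f(x+a)$ is nonconstant on every affine subspace of dimension at
least $k$.
\end{definition}

\begin{theorem}[De Morgan complexity of directional affine dispersers]
\label{thm:main}
Let $f_n:\F_2^n\to\F_2$ be directional affine dispersers for dimension
$k(n)=o(n)$. For all sufficiently large $n$, every De Morgan circuit
computing $f_n$ has at least $5.001n$ gates.
\end{theorem}

Li and Zhong~\cite[Theorem~2 in the full version]{LZ24} constructed
polynomial-time computable directional affine extractors for dimension
$O(n(\log\log\log n)^2/\log\log n)$ with error $2^{-n^{\Omega(1)}}$.
Their first output bit satisfies the hypothesis of
Theorem~\ref{thm:main}. The proof of the theorem itself uses no outside
result. We have not optimized the constant.

\paragraph{Scope of the improvement.}
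Braulov et al.~\cite[Section~1]{BCK26} report that a theorem in a recent
preprint of OpenAI~\cite{Ope26} implies a circuit lower bound of
$n\log^\sigma n$ for element distinctness, for some $\sigma>0$.
We have not checked this implication. If it holds, Theorem~\ref{thm:main}
is not the largest lower bound for a function in $\mathsf P$, and we do
not claim that record. Our contribution is the bound for the entire class
of dispersers. To our knowledge, it is the first bound above $5n$ for
this class and the first single-output bound above $5n$ proved by gate
elimination.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Work & Hard functions & Lower bound\\
\midrule
Schnorr~\cite{Sch74} & Parity & $3n-3$\\
Zwick~\cite{Zwi91} & Certain symmetric functions & $4n-O(1)$\\
Lachish--Raz~\cite{LR01} & Strongly two-dependent functions & $4.5n-o(n)$\\
Iwama--Morizumi~\cite{IM02} & Strongly two-dependent functions & $5n-o(n)$\\
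Theorem~\ref{thm:main} & Directional affine dispersers & $5.001n$\\
\midrule
Reported in~\cite{BCK26} & Element distinctness & $n\log^\sigma n$\\
\bottomrule
\end{tabular}
\caption{Selected lower bounds for De Morgan circuits. The first five
rows use gate elimination.}
\end{table}

\subsection{Related Work}

\paragraph{De Morgan circuits.}
Awarding a bonus for a variable with one outgoing wire is an idea of
Lachish and Raz~\cite{LR01}, also used in~\cite{IM02}. We implement it
differently. Kulikov, Melanich, and Mihajlin~\cite{KMM12} gave a short
proof of $5n-o(n)$ for a linear map with logarithmically many outputs.
The rewriting rule in Lemma~\ref{lem:rewrite}(c) goes back to
Subbotovskaya~\cite{Sub61}.

\paragraph{Dispersers and the full binary basis.}
Demenkov and Kulikov~\cite{DK11} introduced affine dispersers into gate
elimination. Our system of linear equations plays the role of the cyclic
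linear part of Find, Golovnev, Hirsch, and Kulikov~\cite{FGHK16}.
Quadratic restrictions appear in that paper and in the work of Golovnev
and Kulikov~\cite{GK16}. Over the full binary basis, the bounds obtained
from dispersers and extractors include $3.1n-o(n)$~\cite{LY22},
$4n-O(\log n)$~\cite{MS26}, and $4.5624n$~\cite{MSW26}.
Braulov et al.~\cite{BCK26} used directional affine dispersers to prove
a lower bound of $3n/2-O(\log n)$ on multiplicative complexity.

\subsection{Overview of the Techniques}

\paragraph{Five gates per substitution.}
A variable that feeds three gates has a value that removes five gates.
We look for a bounded sequence of substitutions that does better on
average. Three-gate parity gadgets are one obstacle. We replace each
gadget by a linear equation that costs slightly less than three gates.

\paragraph{Variables with one wire.}
Suppose $y$ feeds only the gate $y\wedge u$. Since $f$ must depend on $y$,
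we expect $u$ to be identically one. We cannot conclude this immediately,
because $u$ may vanish at isolated points. We therefore stop counting the
gate and set $y$ aside. Once many variables have been set aside, they
supply a large affine subspace on which the earliest such $u$ is constant.
The disperser property then gives $u\equiv1$.

\paragraph{Postponing a substitution.}
Suppose $x$ and $y$ each feed $x\wedge y$ and one other gate.
Substituting $x=0$ guarantees only four gates. Instead, we impose
$xy=0$ and decide later which variable to fix. Both variables must remain
relevant in the meantime, so the eventual substitution removes a fifth
gate. If $x\wedge y$ has two successors, it removes a sixth.

\paragraph{Finding the sixth gate.}
We show that any gate near the inputs with two successors leads to an
extra gate. If no such gate exists, the circuit contains a large formula.
We then shrink one subformula until two substitutions make its much larger
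sibling irrelevant.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:config}
develops postponed substitutions. Section~\ref{sec:local} contains the
local analysis, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

A literal is a signal or its negation. We write every gate as the AND of
two literals and let the output be a literal. We rename literals freely,
so $t=u\vee v$ also describes a gate. We abbreviate $x\wedge y$ by $xy$
and write $u^\pm$ for an unspecified literal of $u$.

A value of an input \emph{controls} a gate if it determines the gate's
value. When constants are propagated, a gate is \emph{killed} if it
becomes constant. It is \emph{bypassed} if it becomes a literal of its
other input. The \emph{successors} of a signal are the gates reading it.
The \emph{cone} of a gate consists of the gate and all gates from which it
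is reachable. For a formula $F$, let $|F|$ be its number of gates.

Fix a directional affine disperser $f$ for dimension $k=o(n)$. We may
assume $k\ge\sqrt n$. Use the following parameters.
\begin{itemize}
\item Local size bounds: $c=1000$ and $J=300$.
\item Load increment: $\delta=10^{-5}$.
\item Tap bound: $M=2(c+1)W^2$, where $W=2^{1/\delta}$.
\item Valve threshold: $T=2(k+M+1)$.
\end{itemize}
All of these except $T$ are absolute constants.

\section{Gate Elimination with Postponed Substitutions}\label{sec:config}

\subsection{Configurations}

\begin{definition}[Configuration]
A configuration consists of the following data.
\begin{enumerate}
\item A set of variables and a consistent system $\mathcal E$ of affine
equations over $\F_2$, each in exactly three variables. An affine map
$\iota$ embeds the solution space in $\F_2^n$.
\item An ordered list of gates and \emph{valves}. A \emph{single valve}
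owns a variable $y$. It has a list of \emph{taps} and a Boolean function
$\psi$ of the taps, its \emph{guard}. It outputs $y^*\wedge\psi$ for a
fixed literal $y^*$ of $y$. A \emph{double valve} also owns a variable
$x$, has $x$ as a second output, and carries the \emph{promise} $xy=0$.

Owned variables occur in no equation and are read by no gate. The other
variables are \emph{active}. A \emph{signal} is a constant, an active
variable, a gate, or a valve output. Constants and active variables
precede the list, and gates read earlier signals. A tap is either an
earlier signal or a variable owned by a \emph{younger} valve, that is,
one created later.
\item A \emph{load} in $\{0,\delta,2\delta,\ldots,1\}$ on every gate and
every variable.
\item An output, which is a literal of a gate of load one. It equals
$f\circ\iota$ at every \emph{admissible} point, meaning every solution of
$\mathcal E$ that obeys all promises.
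\end{enumerate}
\end{definition}

Let $G$ be the number of gates and $D$ the number of double valves.
The \emph{dimension} $d$ is the dimension of the solution space minus $D$.
The \emph{measure} is
\begin{equation}\label{eq:measure}
 \mu=(1+\delta)G+\tfrac52|\mathcal E|+(\text{total load})-2D.
\end{equation}
The active variables range over an affine space of dimension
$e=d-(\text{number of valves})$. We always maintain
\begin{equation}\label{eq:room}
 e\ge k+M(c+1).
\end{equation}

A gate of load one has a \emph{terminal}, which we count as an additional
outgoing wire. Taps are not wires. The fan-out $\fo(g)$ is the number of
wires leaving $g$. A gate is \emph{private} if its fan-out is one and is a
\emph{node} if its fan-out is at least two. The degree $\deg x$ is the
number of wires leaving the variable $x$. An active variable is
\emph{free} if it occurs in no equation. It is \emph{weak} if it is free
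and has degree two. A \emph{bottom gate} reads two active variables.
Constants and active variables are \emph{shallow}. So is a gate whose cone
has at most $c$ gates and reads no valve output.

To \emph{shut} a valve, set $y^*=0$ and, for a double valve, $x=0$.
Its outputs are then constant, whatever the values of its taps.

\begin{lemma}[Every direction matters]\label{lem:direction}
Shut all valves and impose at most $c+3$ further consistent affine
constraints on the active variables. Let $a\ne0$ be supported on the
active variables and preserve $\mathcal E$. Then adding $a$ changes the
output at some remaining point.
\end{lemma}
\begin{proof}
By Eqn.~\eqref{eq:room}, the remaining points form an affine space of
dimension at least $k$. Apply the disperser property to the images of this
space and of $a$.
\end{proof}

In particular, such a restriction cannot \emph{cut off} a free variable by
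making all its successors independent of it. Also, the output is never a
shallow signal or a valve output. Hence the operations below keep it on a
non-shallow gate.

\subsection{Operations}

The \emph{gain} of an operation is the decrease in $\mu$. When a tap is
moved, its guard is changed so as to compute the same function. Taps on
constants are discarded.

\begin{description}[leftmargin=1.5em]
\item[Add and rewire.] Add a gate of load zero, at cost $1+\delta$. Or, at
no cost, give a gate other earlier inputs without changing its function,
up to negation.
\item[Merge.] If a gate equals a literal of an earlier signal at all
admissible points, redirect its wires and taps to that signal and remove
it. If the signal is a gate, it keeps the larger of the two loads.
The gain is at least one. If a terminal disappears, we gain one more.
\item[Release.] Move the taps on a shallow gate to the variables of its
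cone, and set its load to zero.
\item[Delete.] Let $S$ consist of a gate of fan-out zero and possibly one
private gate feeding it. Let $\lambda<1$ be the largest load in $S$.
Remove $S$, move its taps to the signals entering $S$, and release the
shallow gates among them. We allow two cases.
If at most one entering signal is non-shallow, raise its load, if it is a
gate, to at least $\lambda+\delta$. This gains at least $|S|$, and at
least $(1+\delta)|S|$ if all entering signals are shallow.
If $S$ is one gate with two non-shallow inputs, raise the loads of its
input gates to at least $(1+\lambda)/2$, rounded up to a multiple of
$\delta$. This gains at least zero.
\item[Fix.] Substitute a constant for an active variable, consistently
with $\mathcal E$, or substitute a literal of one free variable for
another. An equation left with fewer than three variables is used to
substitute further and is discarded. Identified variables keep the larger
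load. The dimension drops by at most one.
\item[Absorb.] If a gate computes the sum of two active variables, up to
negation, add a new variable of load zero and an equation defining it as
this sum, at cost $5/2$. Then merge the gate into the new variable.
\item[Eliminate.] Suppose an active variable has no wire, occurs in
exactly one equation, and has load $\lambda<1$. Remove the variable and
its equation. Move its taps to the other two variables and raise their
loads to at least $\lambda+\delta$. This gains at least $3/2-\delta$.
\item[Park.] Suppose the only wire of a free variable $y$ enters
$y^*\wedge u$. Replace this gate by a single valve with tap $u$ and
guard $u$. This gains at least one.
\item[Promise.] Choose literals $x,y$ of two free variables, and require
correctness only where $xy=0$. Apply any of the first four operations.
Then \emph{settle} the promise in one of two ways. The first is to fix
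$x=0$, $y=0$, or $x=\bar y$. The second requires that $x$ and $y$ have one
wire each, entering different gates, where we take the gate of $y$ to be
the earlier one. Replace that gate by a double valve as in Park, and let
the gate of $x$ read the second output. This gains at least three.
Either way, the dimension drops by one.
\end{description}

A tap points to an owned variable only if it pointed there before that
variable's valve was created. Thus the condition on younger valves is
preserved.

\begin{lemma}[Few taps]\label{lem:taps}
At any time, the taps of a valve, together with those it has discarded,
number at most $M$.
\end{lemma}
\begin{proof}
Give weight $2^{(1-\lambda)/\delta}$ to a tap on a variable of load
$\lambda$, and weight $W$ to a tap on a valve output. Give weight
$2(c+1)W2^{(1-\lambda)/\delta}$ to a tap on a gate of load $\lambda$.
A discarded tap has weight one. A new valve has weight at most $M$, and
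every weight is at least one.

No operation increases the total weight. Indeed, raising a load by
$\delta$ halves the weight of a tap. A shallow signal is replaced by at
most $c+1$ variables, and a deletion involves at most two shallow signals
when it also involves a non-shallow one. When all three entering signals
are shallow, their total weight is at most $3(c+1)W$, less than that of
the deleted tap.
\end{proof}

We count gates removed by constants as follows. Suppose no gate has
fan-out zero or a constant input, and fix a free variable $x$.
Let $\mathcal K$ be the set of killed gates. Call such a gate
\emph{double} if both its inputs become constant, and \emph{single}
otherwise. Every wire leaving $x$ or $\mathcal K$ ends at a removed gate
or terminal, and only double gates are reached twice. Hence the gain is at
least
\begin{equation}\label{eq:count}
 \deg x+\sum_{g\in\mathcal K}\bigl(\fo(g)-\mathbf1[g\text{ is double}]\bigr).
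\end{equation}
All terms in the sum are nonnegative. The same count applies when the
constants originate at bottom gates.

\subsection{Settling Promises and Opening Valves}

\begin{lemma}[Settling a promise]\label{lem:settle}
At any moment, a promise $xy=0$ can be settled with further gain at least
two. If one of $x,y$ has at most one wire, the gain can be made at least
three. At most one valve is created, and only when the gain is at least
three.
\end{lemma}
\begin{proof}
Merge gates with constant or repeated inputs, and delete gates of fan-out
zero, until none remain. By Lemma~\ref{lem:direction}, each of $x,y$ has a
wire, since we may set the other to zero. If one has two wires, fix it to
zero and gain two. Otherwise their wires enter different gates: a single
gate takes the same value on two of the three allowed assignments, which
contradicts Lemma~\ref{lem:direction}. A double valve then gains three.

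Now suppose $y$ has at most one wire. If merging, rewiring, releasing, and
deleting can gain one, we do so and apply the first part. Otherwise the
initial simplification leaves the wires of $x$ and $y$ unchanged, and we
may assume $\deg y=1$ and $\deg x\ge2$. If $x=0$ kills a gate,
Eqn.~\eqref{eq:count} gives three. If not, this substitution removes only
the successors of $x$. We then park $y$, unless its gate $b$ is one of
them.

In the remaining case $b=\bar x\bar y$, because $\bar xy$ could be merged
into $y$. If $b$ is a node, fix $x=\bar y$ instead, which kills $b$ and
gains three. If $b$ is private, its successor does not read $x$, since
otherwise we could rewire or merge that successor and delete $b$.
Thus $y$ still has one wire after $x=0$, and we park it.
\end{proof}

\begin{lemma}[The first guard]\label{lem:open}
Let $v$ be the first valve in the list, with output $y^*\wedge\psi$.
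Then $\psi=1$ at all admissible points in either of the following cases.
\begin{enumerate}[label=(\alph*)]
\item There are at least $T$ valves, and at most $T/2$ of them tap $y$.
\item No tap of $v$ is a non-shallow gate.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $v$ is first, $\psi$ depends only on active variables and on at most
$M$ variables owned by younger valves. Suppose it vanishes at an
admissible point. Shut every valve that taps $y$. These valves are older
than $v$, so $\psi$ is unchanged. If $v$ is double, set its second
variable to zero. Flipping $y$ now preserves admissibility and, by
induction along the list, changes no gate or valve output.

This remains true when we vary other variables, provided that the shut
valves stay shut and $\psi$ stays zero. In case~(a), at least
$T/2-M-1=k$ other valves neither tap $y$ nor own a variable tapped by $v$.
Set their second variables to zero and vary their first variables.
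In case~(b), $\psi$ depends on at most $M(c+1)$ active variables. Hold
these fixed and vary the others, using Eqn.~\eqref{eq:room}. In both cases
a nonzero directional derivative of $f$ vanishes on an affine space of
dimension at least $k$, a contradiction.
\end{proof}

When $\psi\equiv1$, we \emph{open} the valve: its variables become active
and replace its outputs. For a double valve, we then apply
Lemma~\ref{lem:settle}, whose gain pays for the last term of
Eqn.~\eqref{eq:measure}. Opening preserves $d$ and does not increase
$\mu$. If it creates a new valve, it gains at least one.

\section{The Local Analysis}\label{sec:local}

A \emph{play} is a sequence of operations. It has \emph{length} at most
$j$ if it lowers the dimension by at most $j$ and creates at most $j$
valves. Its \emph{profit} is its gain minus five times the drop in
dimension. A configuration is \emph{$j$-tight} if no play of length at
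most $j$ has profit at least $2/5$. A \emph{neutral step} is a play of
length at most one with gain at least five. It takes a $j$-tight
configuration to a $(j-1)$-tight one.

A \emph{triangle} consists of a variable $x$, a gate $g=xu$, and a
successor of $g$ that also reads $x$. That successor can either be merged
or be rewired from $x\wedge\bar g$ to $x\wedge\bar u$.
A configuration is \emph{normal} if no gate can be merged or has fan-out
zero, no active variable is constant on the solution space, shallow gates
have load zero, and there is no triangle. We can normalize any
configuration without changing $d$ or increasing $\mu$. The process ends
because each rewiring replaces an input by an earlier signal.

This section proves the following statement. We assume throughout that
Eqn.~\eqref{eq:room} holds with $2J$ to spare.

\begin{proposition}[A profitable play]\label{prop:local}
Suppose a normal configuration has a gate whose cone contains more than
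$c$ gates and reads no valve output. Then it is not $J$-tight.
\end{proposition}

\subsection{Variables and Bottom Gates}

A \emph{private formula} is the cone of a shallow gate in which every gate
is private.

\begin{lemma}[Rewriting]\label{lem:rewrite}
A $1$-tight configuration contains none of the following.
\begin{enumerate}[label=(\alph*)]
\item A gate that can be merged, a shallow gate with a terminal, or a gate
of fan-out zero with a shallow input.
\item A triangle whose first gate is private.
\item A gate that reads a variable $z$ and the root of a private formula
containing $z$.
\item A shallow gate whose cone reads only two variables and contains at
least two other gates, all private.
\item A free variable of degree at most one.
\end{enumerate}
\end{lemma}
\begin{proof}
Each item in (a) gains one. For (b), rewire and delete. For (c), substitute
inside the formula the value of $z$ that does not control the gate. Build
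the resulting smaller formula, rewire, and delete the old one. For (d),
rewire, merge, or absorb the root and delete the other gates, gaining at
least $1/2$. For (e), use Lemma~\ref{lem:direction} or Park.
\end{proof}

Consequently, normalizing a $1$-tight configuration only releases loads,
deletes gates with no shallow input, and rewires triangles whose first
gate is a node.

\begin{lemma}[Majority steps]\label{lem:degree}
In a normal $1$-tight configuration, every free variable has degree two or
three. If $\deg x=3$, then, for a suitable literal, its gates are
$g_1=xu_1$, $g_2=xu_2$, and $g_3=\bar xu_3$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item The gates $g_1,g_2$ are private, and $x=0$ kills no other gate.
This substitution removes $g_1,g_2,g_3$ and the successors or terminals
of $g_1,g_2$. It is neutral.
\item Neither $u_1$ nor $u_2$ is a private gate with a shallow input.
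\item Suppose a wire leaves a shallow signal that stays nonconstant and
has fewer than $c$ gates in its cone. If the wire does not enter $g_1$ or
$g_2$, then it continues through bypassed gates to a surviving gate.
\end{enumerate}
\end{lemma}
We call $g_1,g_2$ the \emph{majority gates} of $x$, call $g_3$ its
\emph{minority gate}, and call $x=0$ its \emph{majority step}.

\begin{proof}
Suppose $\deg x\ge3$, and choose the literal so that $x=0$ controls at
least two gates. List the killed gates in order as $h_1,h_2,\ldots$.
The first is single, and so is the second because there is no triangle.
By Eqn.~\eqref{eq:count} and tightness, $\deg x=3$, all killed gates are
private, and all after $h_2$ are double.

Suppose $h_3$ exists. If $h_2$ reads $x$, then $h_3$ reads $h_1$ and
$h_2$. Up to negation, it is the AND of $x$ and one new gate on the other
inputs of $h_1,h_2$. Add that gate, rewire, and delete $h_1,h_2$.
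Otherwise $h_1=xu$, $h_2=h_1u'$, and $h_3$ reads $h_2$ and $x$. Add the
gate $uu'$, rewire $h_2$ to $x\wedge(uu')$, delete $h_1$, and apply the
rewriting for Lemma~\ref{lem:rewrite}(b). Both plays gain at least
$1-\delta$. This proves (i).

If $u_2$ violates (ii), we can delete it after the majority step, unless
that step removes it. In that case it is the successor of $g_1$. Add a
copy of $u_2$ that reads $u_1$ in place of $g_1$, rewire $g_2$ to the copy,
and delete $u_2$ and $g_1$ together. Again the gain is at least $1-\delta$.

For (iii), the only bypassed gate that can feed $g_2$ is the successor of
$g_1$. Our wire reaches this gate directly or through $g_3$, so the gate
has a shallow input. By (ii) it has another wire, which we follow instead.
The same applies with $g_1,g_2$ exchanged. We cannot end at a terminal,
since it would disappear or could be released after the step.
\end{proof}

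Normalization neither removes a wire of a variable nor changes its
controlling value. Therefore, in every $1$-tight configuration,
\begin{equation}\label{eq:three}
 \text{no free variable has four wires, or three with the same
 controlling value.}
\end{equation}

\begin{lemma}[A variable next to a formula]\label{lem:sibling}
In a normal $1$-tight configuration, suppose a gate $t$ reads an active
variable $z$ and the root of a private formula $B$. Then $z$ is free and
$\deg z+\fo(t)+|B|\le5$.
\end{lemma}
\begin{proof}
Fix $z$ so as to kill $t$, and delete $B$. The gates counted in the
inequality are distinct, by Lemma~\ref{lem:rewrite}(c) and the absence of
triangles. There are at least three of them, and an equation containing
$z$ would gain another $5/2$.
\end{proof}

\begin{lemma}[Bottom gates]\label{lem:bottom}
Let $g=xy$ be a bottom gate in a normal $2$-tight configuration. Then
\textup{(i)} $x$ and $y$ are free, \textup{(ii)} there is no gate
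$x\wedge\bar y$ or $\bar x\wedge y$, and \textup{(iii)} $g$ is private.
\end{lemma}
\begin{proof}
(i) Suppose $x$ occurs in an equation. Fixing $x=0$ gains $5/2$ for each
such equation, at least $\deg x+1$ gates, and the load of $x$. Hence $x$
has one equation, one wire, and load below one. If $y$ is weak, we can
park it after removing $g$ and its successor, for a total of $11/2$.
If $y$ is free of degree three, fixing $y=0$ and eliminating $x$ gains at
least $11/2-\delta$. So $y$ also has one equation and one wire.

If the two equations are the same, flipping both variables changes no
gate when $x\ne y$. This contradicts Lemma~\ref{lem:direction}. Otherwise
fix $y=0$. Either the equation of $x$ is discarded or $x$ can be
eliminated, so the gain is at least $6-\delta$.

(ii) Suppose $x\wedge\bar y$ is a gate. Promise $xy=0$, merge this gate
into $x$, and remove $g$ and one successor of $g$. Now $y$ has at most one
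wire, and Lemma~\ref{lem:settle} brings the gain to six. The other case is
symmetric.

(iii) Suppose $g$ has successors $s_1,s_2$. The promise $xy=0$ removes
these three gates. By Lemma~\ref{lem:settle}, neither variable is weak and
no fourth gate is removed. Thus $\fo(g)=2$, and $g=0$ controls neither
successor. By Lemma~\ref{lem:degree}, $g$ is the minority gate of both
variables. Let $p_1,p_2$ and $q_1,q_2$ be the majority gates of $x$ and
$y$, respectively. They are controlled by the value one.

If neither $p_i$ reads $y$, the step $x=1$ gives $y$ four wires by
Lemma~\ref{lem:degree}(iii), contrary to Eqn.~\eqref{eq:three}.
By (ii), we may therefore assume $p_1=q_1=\bar x\bar y$.

Put $r_i=s_i$ unless $s_i$ is the successor of $p_1$. If, say,
$s_1=g\vee p_1$, the substitution $x=\bar y$ kills $g,p_1,s_1$ and removes
$s_2$. The gate $s_2$ does not read $s_1$, since it could then be merged.
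The count in Eqn.~\eqref{eq:count} now shows that $s_1$ is private and
that $s_1=0$ does not control its successor. Let $r_1$ be that successor.

The step $x=1$ brings $y$ to the gates $r_1,r_2,q_2$, each with
controlling value one. By Eqn.~\eqref{eq:three}, it must remove one of
them. Lemma~\ref{lem:degree}(ii) and the absence of triangles leave only
one possibility: some $r_i$ is the successor of $p_2$. But then the step
$y=1$ brings $x$ to $r_i$ and preserves both $r_i$ and $p_2$. This is a
triangle with a private first gate.
\end{proof}

\begin{lemma}[Two weak variables]\label{lem:pair}
In a normal $2$-tight configuration, let $t$ be a shallow gate whose cone
$F$ has fewer than $c$ gates, all private except possibly $t$. Let
$g=xy$ be a bottom gate of $F$ with $x,y$ weak. The other gates of $x$ and
$y$ are distinct and lie outside $F$. If one is a successor of $t$, then
$t$ is constant when $g=0$.
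\end{lemma}
\begin{proof}
If the two gates coincide, they equal $\bar x\bar y$. Flipping both
variables then changes no gate when $x\ne y$, which is impossible.

Suppose one of them lies in $F$ or is a successor of $t$. Take the earliest
such gate $a$, and say it reads $x$ and $u$. Then $u$ depends on $x,y$ only
through $g$. It cannot control $a$ at a point where $g=0$, since we could
then cut off $x$. So $u$ is constant when $g=0$, and normality puts $g$ in
its cone. Lemma~\ref{lem:rewrite}(c) gives $a\notin F$. Hence $u$ is a
literal of $t$.
\end{proof}

In this situation the \emph{pair step} promises $xy=0$, merges $g$ and its
successor, and settles with a double valve. It is neutral.

\subsection{Nodes}

\begin{proposition}[No small nodes]\label{prop:node}
For $1\le m\le296$, an $(m+1)$-tight configuration has no shallow node
whose cone has at most $m$ gates.
\end{proposition}

We use induction on $m$, and first reduce to normal configurations.
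Rewiring a triangle moves a wire from its first gate $xu$ to $u$.
Suppose that gate is our node. If $u$ is a gate, it becomes a node with a
smaller cone. If $u$ is a variable, we obtain bottom gates $xu$ and
$x\bar u$, which survive normalization and contradict
Lemma~\ref{lem:bottom}(ii). So we may assume normality, and
Lemma~\ref{lem:bottom}(iii) gives the case $m=1$.

Let $m\ge2$, and let $t$ be a node whose cone $F$ has $m$ gates. By
induction, all other gates of $F$ are private. Moreover,
\begin{equation}\label{eq:nonconstant}
 \text{setting a bottom gate of $F$ to zero does not make $t$ constant.}
\end{equation}
Otherwise a promise would remove $F$ and two successors of $t$, and
settling it would bring the gain to at least $m+4\ge6$.

\begin{proof}[Proof of Proposition~\ref{prop:node} for $m=2$]
By Lemma~\ref{lem:sibling} and Eqn.~\eqref{eq:nonconstant}, we have
$t=z\vee g$, where $g=xy$, the variable $z$ is weak, and $\fo(t)=2$.
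The step $z=1$, followed by deleting $g$, is neutral, so it kills only
$t$. The other gate of $z$ and the successors of $t$ therefore have the
form
\[
 s_0=z\wedge r_0,\qquad s_1=t\wedge r_1,\qquad s_2=t\wedge r_2.
\]
If $x$ were weak, its other gate would be some $s_i$, since otherwise we
could park $x$ after this step. But then $y=z=0$ would cut off $x$.
Thus $x$ and $y$ have degree three.

\paragraph{Attaching the variables.}
Call $x$ \emph{major} if $g$ is one of its majority gates. In this case
its majority step brings $z$ to all three $s_i$ with controlling value
zero. By Eqn.~\eqref{eq:three}, it removes one of them. If $x$ is not
major, its majority step makes $t$ a bottom gate. By the case $m=1$ and
Lemma~\ref{lem:degree}(iii), it kills $s_1$ or $s_2$.

\emph{Attach} $x$ to one such $s_i$, choosing a gate that reads $x$
whenever possible. The attachment is \emph{direct} if $s_i$ reads $x$.
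Otherwise $\bar r_i$ is the second majority gate of $x$, which we call its
\emph{link}. A link is not one of the $s_j$. Attach $y$ in the same way.
We record three facts.
\begin{itemize}
\item The variables are attached to different gates, since a common link
would duplicate $g$.
\item At least one variable is major. Otherwise $s_1,s_2$ compute
$t\bar x=z\bar x$ and $t\bar y=z\bar y$, and we could rewire them and
delete $t$.
\item A directly attached gate is private. Indeed, it is a majority gate,
a bottom gate, or a gate that can be rewired into a bottom gate.
\end{itemize}

\paragraph{Wires among the three gates.}
Suppose $s_0$ feeds $s_2$. Then $s_2=t\wedge\bar s_0$, and we may assume
that $y$ is attached to $s_0$ and $x$ to $s_1$. In particular, $y$ is
major. Unless $s_0=zy$, the step $y=0$ makes $s_2$ read $z$ twice.
So $s_0=zy$, and this gate is private. If $x$ is major, its majority step
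creates a triangle with first gate $s_0$. Otherwise that step kills $s_1$
and leaves $s_2=(z\vee y)\wedge\overline{zy}$, contrary to
Lemma~\ref{lem:rewrite}(d). Hence $s_0$ feeds neither $s_1$ nor $s_2$.

A wire from $s_i$, $i\in\{1,2\}$, to another $s_j$ can be rewired to come
from $r_i$. Call a wire from an $s_i$ \emph{outer} if it enters no $s_j$.
Every $s_i$ has an outer wire, since otherwise we could delete it with
gain one.

Call a gate \emph{trapped} if it reads two of the $s_i$ and feeds only the
third. The two gates it reads are then the attached ones. We claim that in
this case a link exists. Suppose both attachments are direct, and perform
the majority step of a major variable. Its attached gate is either
bypassed to $z$ or killed. Accordingly, either the trapped gate or the
third $s_i$ now reads $z$ and the other attached gate. This is a triangle
with a private first gate, which proves the claim.

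\paragraph{The main play.}
Fix $z=0$ and promise $xy=0$. This kills $g,t,s_0,s_1,s_2$. Propagate the
constants and delete any surviving links. Let $\mathcal R$ be the set of
further gates and terminals removed.

We have $|\mathcal R|\ge3$. To see this, follow one outer wire from each
$s_i$. Whenever two wires enter the same gate, that gate is killed, and we
follow one of its wires that enters no $s_j$. This finds three elements of
$\mathcal R$ unless we meet a trapped gate. In that case $\mathcal R$
contains the trapped gate, a link, and the end of an outer wire of the
last $s_i$.

The play lowers the dimension by two. By Lemma~\ref{lem:settle} and
tightness, $|\mathcal R|=3$ and each of $x,y$ retains at least two wires.
Each has lost its wire to $g$ and the wire through which it is attached.
Its third wire must therefore pass through a bypassed node. So
$\mathcal R$ consists of two such nodes and one further element $w$.
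There is no trapped gate, since it would add a link as a fourth element.

We claim that there are exactly three outer wires, and that one of the two
nodes reads both an $s_i$ and its own variable. Each node receives exactly
one constant wire. If $w$ receives at most one outer wire, the three
elements of $\mathcal R$ receive one each, and $w$ lies on the path of at
most one variable. If $w$ receives two, it is killed. Not being trapped,
it feeds one of the nodes, and the remaining outer wire enters the other.
The claim follows in both cases.

Say that this node is $a$ and that it reads $x$ and $s_i$. It is the
minority gate of $x$. Return to the original configuration, rewire all
other wires of $s_i$, and fix $x$ so as to kill $a$. This removes the
three gates of $x$ and two successors or terminals of $a$. We can then
delete $s_i$, which has a shallow input and does not read $x$. The gain is
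at least six, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:node} for $m\ge3$]
By Lemma~\ref{lem:sibling}, both inputs of $t$ are gates, so $F$ has at
least two bottom gates. By induction, no neutral step leaves a shallow
node with a smaller cone.

Suppose a bottom gate of $F$ has two weak variables. By
Lemma~\ref{lem:pair} and Eqn.~\eqref{eq:nonconstant}, its pair step changes
$F$ only at this gate and its successor. The successor is bypassed, since
killing it would gain a sixth gate. The wires of $t$ are preserved, so a
smaller node remains. Hence every bottom gate of $F$ has a variable of
degree three.

Consider the majority step of such a variable. By
Lemma~\ref{lem:degree}, it kills only bottom gates within $F$, and it
preserves each wire of $t$ that enters no majority gate. So the variable
is \emph{collapsing}, meaning that the step removes all of $F$, or
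\emph{blocked}, meaning that one of its majority gates is a successor
of $t$. We first prove the following claim.

\begin{quote}
Two distinct blocked, noncollapsing variables share a bottom gate and
occur nowhere else in $F$.
\end{quote}
After the step of one variable $x$, what remains of $F$ is a private
formula feeding a gate that reads the other variable $x'$. By
Lemma~\ref{lem:rewrite}(c), all occurrences of $x'$ in $F$ have
disappeared. They were therefore in killed bottom gates with $x$, and
there is at most one such gate by Lemma~\ref{lem:bottom}(ii). The claim
follows by symmetry.

\paragraph{Case 1: no variable is collapsing.}
Every bottom gate contains a blocked variable. By the claim, there is only
one blocked variable $x$. Thus $F$ has exactly two bottom gates, $g_1=xy$
and $g_3=\bar xy'$, and $y,y'$ are weak. Since $x$ is not collapsing,
$m\ge4$, and these gates have different successors.

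Fix $x=1$, removing the three gates of $x$ and the successor of $g_3$.
Now $y'$ has one wire, even if $y'$ and $y$ are literals of the same
variable. Its gate is not shallow. Otherwise its other input either is
constant, which gains two more gates, or can be set so as to cut off $y'$.
Parking $y'$ therefore completes a neutral step without affecting $F$ or
the successors of $t$. By tightness, no further constant propagates.
A node with a smaller cone remains, a contradiction.

\paragraph{Case 2: some variable $x$ is collapsing.}
Write its gates as in Lemma~\ref{lem:degree}. Since $t$ is removed, we may
assume $t=g_1\vee v$ with $g_1=xy$. By Lemma~\ref{lem:rewrite}(c), the
possibilities for $v$, up to negation, are
\[
 g_3\quad(m=3),\qquad g_2\vee z^\pm\quad(m=4),\qquad
 g_2\vee g_3^\pm\quad(m=5).
\]
Here $z$ is a variable, $g_2=xu$ is a bottom gate when $m\ge4$, and
$g_3=\bar xz$ when $m\ne4$. The step $x=0$ turns $t$ into a literal of $z$.
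No successor of $t$ reads $z$, since it would then have a repeated input.

Every bottom gate of $F$ contains $x$. No other variable is collapsing,
by Lemmas~\ref{lem:rewrite}(d) and~\ref{lem:bottom}(ii). By the claim, at
most one other variable is blocked.

Suppose $m\ge4$. The variables $y,u$ are distinct by
Lemma~\ref{lem:bottom}(ii). The variables $u,z$ are distinct by
Lemma~\ref{lem:rewrite}(b),(d). If $z$ is a literal of $y$, then $t=1$ at
$x=y=1$ and at one point with $x=0$, for all values of $u$. Fixing $y=1$ or
$x=y$ then makes $t$ constant and gains at least $m+2\ge6$. So neither $y$
nor $u$ passes through $t$ in the step $x=0$. The only other bypassed gate
they could reach is a private bottom gate $g_3$ outside $F$. If either
were weak, it would thus be left with at most one wire. Hence both have
degree three and are blocked, a contradiction.

Finally, suppose $m=3$. By Eqn.~\eqref{eq:nonconstant},
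$t=xy\vee\bar xz$, and $y,z$ are distinct variables. Since $z$ is not
blocked, it is weak. The substitution $x=1$ removes $g_1,g_2,g_3,t$ and
leaves $z$ with one wire. Parking $z$ makes this step neutral, and $t$
has become $y$. So no successor of $t$ reads $y$, and $y$ is weak too.

The majority step $x=0$ must leave $y$ with at least two wires. Its other
gate is therefore bypassed, and by Lemma~\ref{lem:bottom}(ii) it is the
successor $b$ of $g_2$. No successor of $b$ is removed, so $b$ is a node.
Now fix $y$ so as to kill $b$. This removes $g_1$, $b$, and two successors
or terminals of $b$, and we delete $g_2$. Afterwards $t$ either has a
constant input or forms a triangle with $x$ and the private gate $g_3$.
The gain is at least six, a contradiction.
\end{proof}

\subsection{Large Formulas}

\begin{lemma}[Subformulas must share variables]\label{lem:share}
Let $t$ be a shallow gate whose cone has fewer than $c$ gates, all private
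except possibly $t$. Let $A,B$ be its two subformulas, where $A$ may be a
single variable. Let $\beta$ count the leaves of $B$ whose variable occurs
in $A$. If $|B|\ge2\beta+8$, the configuration is not $(|A|+2)$-tight.
\end{lemma}
\begin{proof}
We use induction on $|A|$. If $|A|\le1$, fix the variables of $A$ so as to
kill $t$. This removes $A$, $t$, a successor of $t$, and $B$. The gain is
at least $|A|+10$, and the dimension drops by at most $|A|+1$, so the
profit is at least one.

Let $|A|\ge2$, and suppose the configuration is tight. Normalization
changes neither $A$ nor $B$, since their gates are private and $t$ reads
no variable. Choose a bottom gate in $A$. If both its variables are weak,
apply the pair step. By Lemma~\ref{lem:pair} and tightness, it removes this
gate, bypasses its successor, and leaves $B$ unchanged.

Otherwise apply the majority step of a variable $x$ of this gate. Within
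the formula it kills only bottom gates, so neither $A$ nor $B$ becomes
constant. It shrinks $A$ and removes at most two gates of $B$ for each
occurrence of $x$ in $B$. These occurrences no longer count toward
$\beta$. In both cases the hypothesis holds for a smaller $A$ after one
neutral step.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose the configuration is $J$-tight. In the given cone, take the first
gate whose own cone has at least $297$ gates. By
Proposition~\ref{prop:node}, all other gates in its cone are private.
This cone is thus a formula with $L\ge298$ leaves and at most $593$ gates,
and each proper subformula has at most $296$ gates. Its variables are free
by Lemmas~\ref{lem:sibling} and~\ref{lem:bottom}, so each occurs at most
three times.

For a gate $t$ of the formula, let $L_t$ be its number of leaves. Let
$\sigma_t$ count those leaves whose variable occurs in both subformulas of
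$t$. Applying Lemma~\ref{lem:share} in both directions gives
\begin{equation}\label{eq:shared}
 L_t\le16+2\sigma_t.
\end{equation}
A variable with two occurrences contributes two to $\sum_t\sigma_t$, and
one with three occurrences contributes five. Hence
$\sum_t\sigma_t\le5L/3$.

The gates at depth $i$ and the leaves at depth at most $i$ partition the
leaves into at most $2^i$ parts. Summing Eqn.~\eqref{eq:shared} over these
parts for $i=0,\ldots,4$ yields
\[
 5L\le16\cdot31+\tfrac{10}{3}L.
\]
Thus $L\le297$, a contradiction.
\end{proof}

\section{Proof of the Lower Bound}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $f$ has a circuit of size $s\le6n$. Regard it as a configuration
with no equations or valves, in which only the output gate has positive
load. The potential $\Phi=\mu-5d$ starts at $(1+\delta)s+1-5n$.
We alternate between two phases.

\paragraph{Cleanup.}
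Repeat the following for as long as possible, normalizing before each
repetition and at the end. If Lemma~\ref{lem:open} applies, open the first
valve. Otherwise, if there are at least $T$ valves, shut the first valve
permanently by fixing its variables. Call this a \emph{penalty}.
A penalty lowers $d$ by one, raises $\Phi$ by at most seven, and discards
more than $T/2$ taps. Cleanup never lowers $e$. It terminates because each
repetition lowers the number of valves or replaces one while removing a
gate.

\paragraph{A round.}
After cleanup there are fewer than $T$ valves. Stop if
$e<k+M(c+1)+2J$. Otherwise the hypothesis of Proposition~\ref{prop:local}
holds. Indeed, the first valve taps a non-shallow gate that precedes all
valves, and if there is no valve we use the output gate. Perform a play of
length at most $J$ with profit at least $2/5$. It lowers $e$ by at most
$2J$, so Eqn.~\eqref{eq:room} is maintained.

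\paragraph{Accounting.}
At any time, let $R$ be the number of rounds and $P$ the number of
penalties so far. Let $C$ be the number of valves created while opening
other valves. There are never more than $T+J$ valves, so $\Phi\ge-O(n)$.
Therefore
\[
 \tfrac25R+C\le O(n)+7P.
\]
At most $JR+C$ valves have been created. Lemma~\ref{lem:taps} gives
\[
 PT/2\le M(JR+C).
\]
Since $T\ge\sqrt n$, these inequalities imply $R=O(n)$ and
$P=O(\sqrt n)$. In particular, the procedure stops.

At the end $d=O(k)$ and $\Phi\ge-O(k)$. Each round lowers $d$ by at most
$J$, so $JR+P\ge n-O(k)$. Comparing the initial and final potentials gives
\[
 (1+\delta)s\ge5n+\frac{2n}{5J}-o(n).
\]
With $J=300$ and $\delta=10^{-5}$, this is $s\ge5.0012n-o(n)$, which
exceeds $5.001n$ for all sufficiently large $n$.
\end{proof}

\end{document}
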